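\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,mathrsfs,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}

\begin{document}

\title[Scaling Limits of Degenerate Gradient Systems]{Scaling Limits of
Small Random Perturbations of Degenerate Gradient Systems}
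\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we show that the Markov chain description of a metastable
reversible diffusion requires no non-degeneracy assumption. For every
confining real-analytic potential, in every dimension and whatever the
singularities of its minima and saddles, the motion among the dominant
valleys converges to a Markov chain on each of finitely many time scales,
and the mean transition times obey an Eyring--Kramers law with relative
error $o(1)$. The stationary process also converges on the shorter time
scales at which it crosses entropic barriers or diffuses along a singular
set of minima. The results extend to $C^2$ potentials that are locally
definable in $\Ranexp$, while the convergence to a Markov chain fails for
some $C^\infty$ potentials. We do not compute the relevant capacities. We
prove instead that they cannot oscillate, because a weighted Dirichlet
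energy can be almost minimized by test functions of bounded complexity.
\end{abstract}

\maketitle

\section{Introduction}

At low temperature, a diffusion in a potential with several wells stays for
a long time near the bottom of one well and then moves abruptly to another.
This picture is made precise by proving that the accelerated diffusion
converges to a Markov chain. The published theorems of this kind prescribe
the local shape of the potential at its saddle points. In this section we
recall these theorems and explain how that hypothesis is removed.

\subsection{Perturbed gradient systems: historical review}

Consider the stochastic differential equation in $\R^d$
\begin{equation}\label{sde}
d\bx_\e(t)=-\nabla U(\bx_\e(t))\,dt+\sqrt{2\e}\,d\boldsymbol{w}_t\;.
\end{equation}
Freidlin and Wentzell \cite{FW} showed that the time needed to leave a
minimum of height $h$ over a pass of height $H$ is $e^{(H-h+o(1))/\e}$. When
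the critical points are non-degenerate, the mean of this time is equivalent
to $Ce^{(H-h)/\e}$, with a constant given by the Hessians of $U$. This is
the Eyring--Kramers law, proved by Bovier, Eckhoff, Gayrard and Klein
\cite{BEGK}; see \cite{HKN} for its spectral form.

The description of the successive transitions came later. Sugiura \cite{Su}
studied finite-dimensional distributions. Rezakhanlou and Seo \cite{RS}
proved that the trace of \eqref{sde} on the deepest valleys converges, as a
process, to a Markov chain. This was extended to non-reversible diffusions
with a Gibbs invariant measure \cite{LS} and to the whole hierarchy of time
scales \cite{LLS}. In \cite{RS,LS,LLS} the relevant critical points are
non-degenerate, and the proofs use an explicit Gaussian test function near
each saddle.

\subsection{Perturbed gradient systems: degenerate potentials}

Degenerate critical points are unavoidable at bifurcations, in the presence
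of continuous symmetries, and in over-parametrized statistical models. Sharp
asymptotics are known for several classes of them. Berglund and Gentz
\cite{BG} treated non-quadratic saddles in normal form. Avelin, Julin and
Viitasaari \cite{AJV} computed the capacity of saddles that are
asymptotically of the form $G(x_2,\dots,x_d)-g(x_1)$ with $g$ and $G$ convex.
Assal, Bony and Michel \cite{ABM} considered Morse--Bott potentials, and
Delande \cite{De} considered isolated critical points with diagonal monomial
normal forms. Wang and Zhu \cite{WZ} allowed arbitrary analytic wells joined
by one non-degenerate saddle. For general potentials, Le Peutrec, Nier and
Viterbo \cite{LNV} obtained the logarithmic asymptotics of the small
eigenvalues, and separated this question from the local analysis on which
the prefactors depend.

For an arbitrary analytic potential, resolution of singularities gives the
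Gibbs mass of a well. It does not give the capacity of a saddle, which is
the value of a variational problem involving the Euclidean metric. Moreover,
the jump rates of a limiting chain are limits of ratios of capacities. Hence
even estimates that are sharp up to a constant factor would not show that a
scaling limit exists.

\subsection{Main result}

Let $U$ be any confining real-analytic function. Its sets of minima and of
saddles may be singular and of positive dimension, and any number of valleys
may meet at one saddle. Our main result, Theorem \ref{main}, states that the
conclusion of \cite{RS} remains true. There are finitely many time scales of
the form
\[
\e^{\alpha}\,\ell(\e)\,e^{D/\e}\;,
\]
where $\ell$ is slowly varying and non-oscillating, and on each of them the
motion among the dominant valleys converges to a Markov chain. Theorem
\ref{ek} is the corresponding Eyring--Kramers law.

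A degenerate potential also has non-trivial dynamics on polynomial time
scales. Theorem \ref{all} shows that the stationary process converges on
these as well. In particular, it converges weakly on the scale $1/\e$, at
which it diffuses along the set of minima. Larsson \cite{La} recently
identified candidate limits in this regime and left weak convergence open.
Theorem \ref{all} establishes the convergence for the stationary process.

Smoothness of $U$ is not sufficient: by Proposition \ref{counter}, Theorem
\ref{main} fails for a $C^\infty$ potential on the line with five critical
points.

\subsection{Methodology}

Functions of one variable that are definable in an o-minimal structure have
limits. Capacities are not known to be definable, since they are infima over
an infinite-dimensional space. Our main step, Theorem \ref{test}, shows that
the infimum can be restricted to a \emph{finite-dimensional definable family
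of test functions} at the cost of a factor $1+\eta$, uniformly in $\e$. The
theorem applies to every definable family of weights and does not refer to
critical points.

It is proved by induction on the dimension. Around any center, and away from
a bounded number of exceptional radii, the energy of an annulus is close to
that of a one-dimensional electrical network, whose nodes come from the
induction hypothesis on spheres. We then decompose a ball into such annuli
by a bubbling argument. The passage from capacities to processes follows the
Poisson equation method of \cite{RS}, in the resolvent form of \cite{LMS}.

\subsection{Scope of the results}

The limiting rates and the prefactors are characterized as limits and
equivalents of capacities. We give no closed formula for them. We do not
identify the limit on the scale $1/\e$ with the candidates of \cite{La}.
Finally, for a process started in a shallow valley we obtain the mean
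transition time, but not the law of the valley that it reaches.

\subsection{Related works}

Approximation of high-contrast conductors by networks is a classical idea;
see \cite{BP} for the case of non-degenerate saddles. Our decomposition into
annuli and cores is modeled on bubble trees \cite{PW}. Uniform Poincar\'e
inequalities for definable families of domains appear in \cite{VV}.
Parametric integrals of subanalytic functions were shown to be definable in
\cite{CLR}. We need an approximate version for exponential integrands, which
we prove by the asymptotic integration method of Rosenlicht \cite{Ro}.

\section{Model and Main result}

In Section \ref{s21} we state the assumptions on $U$, in Section \ref{s22}
we introduce the invariant measure and the capacities, and in Section
\ref{s23} we state the results.

\subsection{Potential function and its landscape}\label{s21}

\subsubsection{Definable functions}
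A set or a function is \emph{definable} if it is definable with real
parameters in the structure $\Ranexp$. This means that it is described by a
first-order formula built from $+$, $\times$, $<$, the exponential function,
and restrictions of analytic functions to compact cubes. A family
$(f_p)_{p\in P}$, with $P\subset\R^m$, is definable if $P$ and
$(p,x)\mapsto f_p(x)$ are. The structure $\Ranexp$ is o-minimal \cite{DMM}.
We use freely the following consequences, for which we refer to \cite{vdD}.
\begin{itemize}
\item Suprema, limits, derivatives and closures of definable objects are
definable. A definable family of non-empty sets has a definable selection
(\emph{definable choice}).
\item A definable subset of $\R$ is a finite union of points and intervals.
A definable function of one variable is piecewise $C^1$ and monotone. In a
definable family, the number of pieces is bounded.
\item A definable function on a non-empty set $X$ is continuous outside a
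set whose closure has dimension less than $\dim X$. On an open set it is
$C^1$ outside a closed null set. A bounded definable function of
$(t,\omega)$, $t\in\R$, which is continuous in $\omega$ for each $t$, is
jointly continuous outside finitely many values of $t$.
\item A bounded connected definable set is connected by rectifiable paths. A
definable $C^1$ function has finitely many critical values.
\end{itemize}

A \emph{scale} is a positive definable function of $\e\in(0,\e_0)$. The ratio
of two scales has a limit in $[0,\infty]$ as $\e\to0$. A scale is \emph{of
Kramers type with barrier $D\in\R$} if it equals
$\e^\alpha\ell(\e)e^{D/\e}$, where $\alpha\in\R$ and $\ell$ is a scale with
$\e\ell'(\e)/\ell(\e)\to0$. We write $f\sim g$ if $f/g\to1$.

\subsubsection{Assumptions on $U$}
Throughout the article, except in Proposition \ref{counter}, we assume that
\begin{equation}\label{ass}
U\in C^2(\R^d)\text{ is definable on every ball},\quad
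\lim_{|x|\to\infty}U(x)=\infty\;,\quad\int e^{-U}dx<\infty\;.
\end{equation}
The first condition holds for every real-analytic $U$. The last one gives
\begin{equation}\label{tail}
\int_{\{U\ge s\}}e^{-U/\e}dx\le C_s\,e^{-s/\e}\qquad(s\in\R,\ \e\le1)\;.
\end{equation}

\subsubsection{Metastable valleys}\label{s213}
Let $h=\min U$, and fix $a>0$ such that $U$ has no critical value in
$(h,h+4a]$. The valleys $\cV_1,\dots,\cV_n$ are the connected components of
$\{U<h+a\}$. For a valley $\cV$ and $a\le b\le4a$, let $\cV^{b}$ be the
component of $\{U<h+b\}$ that contains it. As there are no critical values
in this range, the sets $\cV_1^b,\dots,\cV_n^b$ are bounded $C^2$ domains
with disjoint closures, and each contains exactly one component of
$\{U\le h\}$.

\subsection{Invariant measure}\label{s22}

The generator, the invariant measure and the Dirichlet form of \eqref{sde}
are
\[
\sL_\e=\e\Delta-\nabla U\cdot\nabla\;,\qquad
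\mu_\e(dx)=Z_\e^{-1}e^{-U/\e}dx\;,\qquad
\sD_\e(u)=\e\int|\nabla u|^2d\mu_\e\;.
\]
Since $\mu_\e$ is finite, the diffusion is recurrent and does not explode
\cite[Section 1.6]{FOT}. The following is proved in Section \ref{sec4}.

\begin{prop}\label{mass}
The limits $\pi(i)=\lim_{\e\to0}\mu_\e(\cV_i)$ exist, and their sum is $1$.
\end{prop}

The \emph{dominant} valleys are those indexed by $S_\star=\{i:\pi(i)>0\}$.
For $A\subset S_\star$ let $\cV_A=\bigcup_{i\in A}\cV_i$, and write
$\cV_\star=\cV_{S_\star}$. For $f\in\R^{S_\star}$ set
\begin{equation}\label{Qe}
Q_\e(f)=\inf\{\sD_\e(u):u=f(i)\text{ on }\cV_i\text{ for }i\in S_\star\}\;.
\end{equation}
We call a quadratic form on $\R^N$ a \emph{Laplacian} if it equals
$\sum_{i<j}b_{ij}(f_i-f_j)^2$ with $b_{ij}\ge0$. A non-negative quadratic
form that vanishes on constants and does not increase under $f\mapsto|f|$ is
a Laplacian, as one sees by taking $f=\one_{\{i\}}-\one_{\{j\}}$. Thus $Q_\e$
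is a Laplacian. We denote its coefficients by $c_\e(i,j)=c_\e(j,i)$ and put
$c_\e(A,B)=\sum_{i\in A,j\in B}c_\e(i,j)$.

\subsection{Main result}\label{s23}

Given a time scale $\theta_\e$, let $\widehat\bx_\e(t)=\bx_\e(\theta_\e t)$
and
\[
S^\e(t)=\sup\Big\{s\ge0:\int_0^s\one_{\cV_\star}(\widehat\bx_\e(r))\,dr\le t\Big\}\;.
\]
The trace process $\widehat\bx_\e(S^\e(t))$ takes values in
$\overline{\cV}_\star$. Given also a partition $\cP$ of $S_\star$, let
$\by_\e(t)$ be the block $A\in\cP$ for which
$\widehat\bx_\e(S^\e(t))\in\overline{\cV}_A$.

\begin{thm}\label{main}
Assume \eqref{ass} and $|S_\star|\ge2$. There are scales
$\theta^1_\e,\dots,\theta^q_\e$ of Kramers type, with
$\theta^k_\e/\theta^{k+1}_\e\to0$, and partitions $\cP_1,\dots,\cP_{q+1}$ of
$S_\star$, where $\cP_1$ consists of the singletons and
$\cP_{q+1}=\{S_\star\}$, such that the following holds for each $k\le q$,
with $\theta_\e=\theta^k_\e$ and $\cP=\cP_k$.
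\begin{enumerate}
\item For distinct $A,B\in\cP_k$, the limit
$c_k(A,B)=\lim_{\e\to0}\theta_\e\,c_\e(A,B)$ exists and is finite. These
limits are not all zero. The blocks of $\cP_{k+1}$ are obtained by merging
each communicating class of the Markov chain $\by$ on $\cP_k$ with jump
rates $c_k(A,B)/\pi(A)$.
\item For $A\in\cP_k$ and any initial distributions concentrated on $\cV_A$,
the process $\by_\e$ converges in law in $D([0,\infty),\cP_k)$ to $\by$
started from $A$.
\item For every $t>0$,
\[
\lim_{\e\to0}\sup_{x\in\cV_\star}\mathbb{E}_x\int_0^t
\one\{\widehat\bx_\e(s)\notin\cV_\star\}\,ds=0\;.
\]
\end{enumerate}
\end{thm}

The second result concerns an arbitrary well. Let $h'\in\R$, and let
$\mathcal M$ be a connected component of $\{U\le h'\}$ on which
$U\equiv h'$, for instance a strict local minimum. Suppose that it is not
the only component, and let $H$ be the least level at which $\mathcal M$ is
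connected in $\{U\le H\}$ to another one. Fix $a>0$ such that there is no
critical value in $(h',h'+4a]$. Let $\cV$ be the component of $\{U<h'+a\}$
containing $\mathcal M$, and let $\tau$ be the hitting time of
$\mathcal D=\{U\le h'+a\}\setminus\overline\cV$.

\begin{thm}\label{ek}
Assume \eqref{ass}. There is a scale $\e^\alpha\ell(\e)e^{(H-h')/\e}$ of
Kramers type such that, uniformly in $x\in\cV$,
\[
\mathbb{E}_x[\tau]=(1+o(1))\,\e^\alpha\ell(\e)\,e^{(H-h')/\e}\;.
\]
\end{thm}

The third result includes the time scales on which the process moves inside
a valley.

\begin{thm}\label{all}
Assume \eqref{ass}, and let $\bx_\e(0)$ have law $\mu_\e$. Let $\theta_\e$ be
any scale such that $1/\e\le\theta_\e\le e^{K/\e}$ for some $K$.
\begin{enumerate}
\item The finite-dimensional distributions of $\widehat\bx_\e$ converge.
\item If $\theta_\e=1/\e$, then $\widehat\bx_\e$ converges in law in
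$C([0,\infty),\R^d)$ to a process with values in $\{U=h\}$.
\item There is a definable family of partitions
$\mathcal W^\e_1,\dots,\mathcal W^\e_N$ of $\R^d$, independent of
$\theta_\e$, with the following property. If $\e\theta_\e\to\infty$, there is
a stationary reversible Markov process $\mathbf z$ on $\{1,\dots,N\}$, whose
transition function may be discontinuous at time $0$, such that
\[
\mathbb E\prod_{j=1}^mf^\e_j(\widehat\bx_\e(t_j))
=\mathbb E\prod_{j=1}^m\mu_\e\big(f^\e_j\,\big|\,\mathcal W^\e_{\mathbf z(t_j)}\big)+o(1)
\]
for all $t_1<\dots<t_m$ and all uniformly bounded measurable $f_j^\e$.
\end{enumerate}
\end{thm}

\begin{prop}\label{counter}
There is $U\in C^\infty(\R)$, quadratic at infinity, whose critical points
are three non-degenerate global minima and two maxima, with the following
property. Let $\cP$ consist of the singletons and start from the middle
minimum. Then for no function $\theta_\e$ does $\by_\e$ converge to a Markov
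chain that leaves its initial state.
\end{prop}

The article is organized as follows. Section \ref{sec3} constructs the test
functions. Section \ref{sec4} deduces the asymptotics of capacities and
defines the time scales. Section \ref{sec5} studies a Poisson equation.
Sections \ref{sec6} and \ref{sec7} complete the proofs of the results above.
A lemma on integration is proved in the appendix.

\section{Test functions}\label{sec3}

A \emph{weight} is a positive function that is bounded, and bounded away
from zero, on every ball. In this section $(w_p)_{p\in P}$ is a definable
family of weights on $\R^d$. The bounds need not be uniform in $p$. We write
$E_G(u)=\int_G|\nabla u|^2w_p\,dx$. Balls are closed, and $2B$ is the ball
with the same center as $B$ and twice its radius. A quantity is
\emph{uniformly bounded} if it has a bound that depends only on the family
and on the accuracy parameters.

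A \emph{surgery} is a map $u\mapsto\widetilde u=\zeta u+v$, where $\zeta$ and
$v$ are definable Lipschitz functions and $0\le\zeta\le1$. It is
\emph{supported in} $G$ if $\zeta=1$ and $v=0$ outside $G$. It \emph{clears}
$G$ if $\zeta=0$ on $G$, so that $\widetilde u=v$ there. A composition of
surgeries is a surgery, and it clears every set cleared by one of its
factors.

\begin{thm}\label{test}
For every $\eta>0$ there are an integer $N$ and a definable family of
surgeries such that the following holds for every $p$ and every ball $B$,
of radius $r$.
\begin{enumerate}
\item There is a partition $C_1,\dots,C_N$ of $B$, depending definably on
$(p,B)$, such that for all Lipschitz $u$,
\[
\sum_i\inf_{c\in\R}\int_{C_i}(u-c)^2w_p\le\eta r^2E_{2B}(u)\;.
\]
\item For every Lipschitz $u$, the family contains a surgery that is
supported in $2B$, clears $B$, and satisfies
\[
E_{2B}(\widetilde u)\le(1+\eta)E_{2B}(u)\;,\qquad
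\int(\widetilde u-u)^2w_p\le\eta r^2E_{2B}(u)\;.
\]
\end{enumerate}
\end{thm}

For fixed $p$, Lipschitz functions are dense in $H^1(2B)$. Hence the theorem
extends to $u\in H^1(2B)$, with $2\eta$ in place of $\eta$.

\begin{rem}\label{sphere}
Theorem \ref{test} in dimension $n$ implies the following for a definable
family of weights on the sphere $\Sph^n$, with energy $E$ and weighted $L^2$
norm $\|\cdot\|$. There is a definable family of partitions into $N$ sets
whose conditional expectations $\Pi$ satisfy $\|u-\Pi u\|^2\le\eta E(u)$.
There is also a definable family $\cF$ of Lipschitz functions which
contains, for each Lipschitz $u$, a function $v$ with
$E(v)\le(1+\eta)E(u)$ and $\|v-u\|^2\le\eta E(u)$. Indeed, stereographic
projection is conformal, so it turns $E$ into a weighted Euclidean energy,
and we apply the theorem to the two hemispheres in succession. For $n=0$
both statements are trivial.
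\end{rem}

We prove Theorem \ref{test} by induction on $d\ge1$. Thus we may use Remark
\ref{sphere} on $\Sph^{d-1}$.

\subsection{Two preliminary lemmas}

We write $x\approx_\eta y$ if $x\le(1+\eta)y$ and $y\le(1+\eta)x$. The first
lemma is proved in the appendix.

\begin{lem}\label{int}
Let $(f_p)$ be a definable family of non-negative functions on $\R^n$, each
of them bounded and with bounded support, and let $\eta>0$.
\begin{enumerate}
\item If $n=1$, there is a definable family of Lipschitz functions $G_p$
such that $G_p'\approx_\eta f_p$ outside a finite set.
\item There is a definable function $I$ with $I(p)\approx_\eta\int f_p$.
\item There is a definable family of maps $\Gamma_p:(0,1)^n\to\R^n$ such
that, if $\int f_p>0$, the image of Lebesgue measure under $\Gamma_p$ has a
density that is $\approx_\eta f_p/\int f_p$ almost everywhere.
\end{enumerate}
\end{lem}

By using spherical coordinates, we obtain (2) and (3) for functions on
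$\Sph^n$. On $\Sph^0$ they are obvious, with $\Gamma_p$ defined on $(0,1)$.

\begin{lem}\label{tree}
Let $Q$ be a Laplacian on $\R^N$. There is a collection $\cT$ of subsets of
$\{1,\dots,N\}$, depending definably on $Q$, such that $\one$ and the
$\one_S$, $S\in\cT$, form a basis of $\R^N$ with the following property. If a
seminorm $|\cdot|$ vanishes on $\one$ and $|\one_S|^2\le\gamma Q(\one_S)$ for
all $S\in\cT$, then $|c|^2\le N^3\gamma Q(c)$ for all $c\in\R^N$.
\end{lem}

\begin{proof}
Take a spanning tree of the complete graph that maximizes the sum of the
coefficients $b_{ij}$. Removing an edge $ij$ splits the tree into two parts.
Let $S$ be one of them, and let $\cT$ be the collection of these sets. By
maximality, every pair separated by $S$ has coefficient at most $b_{ij}$, so
$Q(\one_S)\le N^2b_{ij}$. If $c=c_0\one+\sum_Sc_S\one_S$, then
$|c_S|=|c_i-c_j|$. Hence
$|c|^2\le N\sum_Sc_S^2|\one_S|^2\le N^3\gamma Q(c)$.
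\end{proof}

\subsection{One-dimensional networks}

A \emph{ladder with $N$ rails} on a compact interval $I$ is a functional
\[
\cE(f)=\int_I\Big[\sum_im_i(t)f_i'(t)^2+\sum_{i<j}b_{ij}(t)(f_i(t)-f_j(t))^2\Big]dt\;,
\qquad f\in H^1(I,\R^N)\;,
\]
where $m_i>0$, $b_{ij}\ge0$, and the functions $m_i$, $1/m_i$, $b_{ij}$ are
bounded. We write $\cE_J$ for the integral over $J\subset I$.

\begin{prop}\label{ladder}
For every definable family of ladders and every $\eta>0$, there is a
definable family of Lipschitz maps with the following property. For each
ladder in the first family and each $f$, the second family contains a map
$\widetilde f$ with the same boundary values as $f$ and with
$\cE(\widetilde f)\le(1+\eta)\cE(f)$.
\end{prop}

\begin{proof}
We use induction on $N$, the case $N=0$ being empty. We may take $\eta$
small. In this proof $C$ depends only on $N$.

\emph{Step 1: normalization.} The minimal energy with boundary values
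$c\in\R^{2N}$ is a Laplacian $Q(c)$, and the minimizer $f^c$ is linear in
$c$. Every $g$ with boundary values $c$ satisfies
$\cE(g)=Q(c)+\cE(g-f^c)$. It suffices to treat the maps $f^{\one_S}$. Indeed,
we can approximate them for $S\in\cT$ and extend linearly, keeping constants
unchanged. Lemma \ref{tree} then bounds the energy of the error by
$C\eta Q(c)$.

We may thus assume that $f$ has values in $[0,1]^N$ and boundary values in
$\{0,1\}$. If $\cE(f)=0$, then $f$ is constant. Otherwise we multiply $\cE$ by
a constant, regarded as a new parameter, so that $\cE(f)=1$. We look for
$\widetilde f$ with $\cE(\widetilde f)\le1+C\eta$. By Lemma \ref{int}(1) we
can make a definable change of variable after which
\[
\tfrac12\le\max\{1/m_i(t),\,b_{jk}(t):i,\ j<k\}\le1\;.
\]

\emph{Step 2: subdivision.} Let $\vartheta\in(0,1/2)$. Up to a finite set,
$I$ is the union of a uniformly bounded number of intervals of the following
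two types.
\begin{itemize}
\item[(A)] All the $b_{jk}$ are at most $\vartheta$, and $m_i\le2$ for one
fixed $i$.
\item[(B)] There are a constant $\beta\ge\vartheta\eta^{2N^2}$ and a fixed
non-empty set of \emph{strong} pairs, such that $b_{jk}\ge\beta$ for strong
pairs and $b_{jk}\le\eta^2\beta$ for the others. Call the components of the
graph of strong pairs \emph{classes}. There are constants $\lambda_i\ge0$,
with sum $1$ on each class $\mathcal K$, such that
$\lambda_i\sum_{j\in\mathcal K}m_j\le(1+\eta)m_i$ for $i\in\mathcal K$.
\end{itemize}
Indeed, at each $t$ one of the intervals
$(\vartheta\eta^{2l+2},\vartheta\eta^{2l})$, $0\le l\le N^2$, contains no
$b_{jk}(t)$, and the $\lambda_i$ can be taken from a finite set. The number
of intervals of type (A) has a bound independent of $\vartheta$, because
$\vartheta$ can be treated as a parameter.

Let $R$ be large. On each interval of type (B) longer than $2R$, choose
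within distance $R$ of each end a point at which
$|f_j-f_k|\le(\beta R)^{-1/2}$ for all strong pairs, and cut the interval at
these two points. Let $Y$ be the union, over all these points $t$ and all
classes $\mathcal K$, of the convex hulls of $\{f_i(t):i\in\mathcal K\}$. If
$R$ is large enough, then $|Y|\le\eta$. Compose each $f_i$ with
$s\mapsto|[0,s]\setminus Y|/|[0,1]\setminus Y|$. This preserves the boundary
values, leaves $\cE(f)\le(1-\eta)^{-2}$, and makes $f$ constant on classes at
the cut points. We now treat each interval $J$ separately, keeping the
values of $f$ at its ends.

\emph{Step 3: long intervals of type (A).} Minimize the sum over pairs with
respect to the coordinate $f_i$, at each $t$, and drop the term
$m_if_i'^2$. This gives a definable ladder with $N-1$ rails, in which
$(f_j)_{j\ne i}$ has energy at most $\cE_J(f)$. Apply the induction
hypothesis to the restrictions of these ladders to all subintervals, a family
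which does not depend on $\vartheta$. We obtain $(\widetilde f_j)_{j\ne i}$,
which we truncate to $[0,1]$.

Let $g(t)\in[0,1]$ be a definably chosen optimal value of the $i$th
coordinate. For $\gamma>0$, let $X$ be the closure of the set consisting of
the ends of $J$ and of the points where $g$ fails to be $C^1$ with
$|g'|\le\gamma$. There is $K$, independent of $\vartheta$ and $\gamma$, that
bounds the variation of $g$ and the number of components of $X$. The
$1/\gamma$-neighborhood $X'$ of $X$ in $J$ therefore has length at most
$3K/\gamma$. Let $\widetilde f_i=g$ outside $X'$, and interpolate affinely on
the components of $X'$, using the prescribed values at the ends of $J$. If
$|J|>2R\ge1/\gamma$, then $|\widetilde f_i'|\le\gamma$, and the variation of
$\widetilde f_i$ is at most $K+2$. Hence
\[
\cE_J(\widetilde f)\le(1+\eta)\cE_J(f)+2\gamma(K+2)+3NK\vartheta/\gamma\;.
\]
We choose first $\gamma$ and then $\vartheta$ so that the additive errors
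have sum at most $\eta$. After that we choose $R$.

\emph{Step 4: middle parts of long intervals of type (B).} Replace each
$f_i$, $i\in\mathcal K$, by $\bar f_i=\sum_{j\in\mathcal K}\lambda_jf_j$. The
boundary values do not change. By Jensen's inequality, $\sum m_if_i'^2$ is
multiplied by at most $1+\eta$. Strong pairs no longer contribute. For any
other pair,
\[
b_{jk}(\bar f_j-\bar f_k)^2\le(1+\eta)b_{jk}(f_j-f_k)^2
+C\eta\beta\sum_{lm\text{ strong}}(f_l-f_m)^2\;.
\]
Thus $\cE_J(\bar f)\le(1+C\eta)\cE_J(f)$. On maps that are constant on
classes, $\cE_J$ is a ladder with fewer rails, and the induction hypothesis
applies.

\emph{Step 5: short intervals.} The remaining intervals have uniformly
bounded total length. Cut them into pieces of length at most $\rho$. On each
piece let $\widetilde f_i$ be the affine function of $G_i$ with the same end
values as $f_i$, where $G_i'\approx_\eta1/m_i$. By the Cauchy--Schwarz
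inequality, $\int m_i\widetilde f_i'^2\le(1+C\eta)\int m_if_i'^2$. Since
$m_i\ge1$, we also have $|\widetilde f_i-f_i|\le C\rho^{1/2}$. As
$b_{jk}\le1$, the other terms change by at most $\eta$ in total if $\rho$ is
small.
\end{proof}

\subsection{Test functions on annuli}

Let $0<\eta\le1/4$. For an annulus
$A=A(x;r_1,r_2)=\{y:r_1\le|y-x|\le r_2\}$ with $0\le8r_1<r_2$, put
\[
A^\circ=A(x;2r_1,(1-\eta)r_2)\;,\quad A^-=A(x;r_1,4r_1)\;,\quad
A^+=A(x;(1-2\eta)r_2,r_2)\;.
\]

\begin{prop}\label{annulus}
There are constants $N,M,C$, positive definable functions
$\sigma_1\le\dots\le\sigma_N$ of $(p,x)$, and a definable family of surgeries
with the following property. Call $A=A(x;r_1,r_2)$ \emph{admissible} if no
$\sigma_j(p,x)$ lies in $[r_1/M,Mr_2]$. If $A$ is admissible, then:
\begin{enumerate}
\item $A$ has a partition into $N$ sets $C_i$, depending definably on
$(p,A)$, such that $\sum_i\inf_c\int_{C_i}(u-c)^2w_p\le Cr_2^2E_A(u)$ for all
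Lipschitz $u$.
\item For each Lipschitz $u$, the family contains a surgery that is supported
in $A$, clears $A^\circ$, and satisfies
\[
\int(\widetilde u-u)^2w_p\le r_2^2E_A(u)\;,\qquad
E_Z(\widetilde u)\le(1+\eta)E_Z(u)\quad\text{for }Z=A,\,A^-,\,A^+.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $y=x+e^t\omega$ with $\omega\in\Sph^{d-1}$. Let $\|\cdot\|_t$ and $E_t$
be the norm and the energy on the sphere for the weight
$W_t(\omega)=e^{(d-2)t}w_p(x+e^t\omega)$. For the shell $Z$ corresponding to
an interval $J$ of values of $t$,
\[
E_Z(u)=\int_J\big(\|\partial_tu\|_t^2+E_t(u)\big)dt\;,\qquad
\int_Zu^2w_p=\int_Je^{2t}\|u\|_t^2\,dt\;.
\]
Let $\delta>0$ be small. In this proof $C$ denotes absolute constants. We
shall construct a definable \emph{exceptional set} $T=T(p,x)\subset\R$ of
uniformly bounded length, starting from $\{0\}$ and enlarging it several
times. In particular, we may add to $T$ any finite set that depends
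definably on $(p,x)$.

\emph{Step 1: cells.} By Remark \ref{sphere}, there are partitions
$C_1(t),\dots,C_N(t)$ of the sphere, definable in $(p,x,t)$, with
\begin{equation}\label{poin}
\|u-\Pi_tu\|_t^2\le\delta^4E_t(u)\;.
\end{equation}
Let $m_i(t)=\int_{C_i(t)}W_t$. We identify $c\in\R^N$ with the function
$\sum_ic_i\one_{C_i(t)}$, so that $\|c\|_t^2=\sum_im_i(t)c_i^2$. Choose
definable functions $\widetilde m_i\approx_\delta m_i$. We arrange that on
each component of $\R\setminus T$, every $e^t\widetilde m_i(t)$ is continuous
and monotone, and is either positive or identically zero. Cells of measure
zero play no role and are dropped.

\emph{Step 2: averages with a controlled derivative.} By Lemma \ref{int}(3),
there are definable maps $\Gamma_i(t,z)\in\Sph^{d-1}$, with $z$ in a unit
cube, such that the law of $\Gamma_i(t,\cdot)$ has density at most
$(1+\delta)W_t\one_{C_i(t)}/m_i(t)$ whenever $m_i(t)>0$. The curves
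$t\mapsto\Gamma_i(t,z)$ have uniformly bounded variation. Let $X_z$ be the
closure of the set of $t$ at which this curve fails to be $C^1$ with speed at
most $\delta$. Its length and its number of components are uniformly bounded.
Put $\beta_i(t,z)=\min\{1,\operatorname{dist}(t,X_z)\}$. Then
$\iint(1-\beta_i)\,dt\,dz$ is uniformly bounded. By Chebyshev's inequality and
Lemma \ref{int}(2), we can enlarge $T$ so that
$\int\beta_i(t,z)\,dz\ge1-\delta$ for $t\notin T$.

For a Lipschitz function $u$ and $t\notin T$, define
\[
f_i(t)=\frac{\int u(t,\Gamma_i(t,z))\,\beta_i(t,z)\,dz}{\int\beta_i(t,z)\,dz}\;.
\]
By Jensen's inequality, $\|f-\Pi_tu\|_t^2\le2\|u-\Pi_tu\|_t^2$, and hence
\begin{equation}\label{uf}
\|u-f(t)\|_t^2\le3\delta^4E_t(u)\;.
\end{equation}
Since $\beta_i$ vanishes on $X_z$ and $|\partial_t\beta_i|\le1$, the function
$f_i$ is locally Lipschitz. Since the law of $\Gamma_i(t,\cdot)$ is absolutely
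continuous, the chain rule applies for almost all $(t,z)$ and gives
\[
|f_i'(t)|\le\frac1{1-\delta}\int\big(|\partial_tu|+\delta|\nabla_\omega u|
+|u-f_i(t)|\big)(t,\Gamma_i(t,z))\,dz\;.
\]
Using the Cauchy--Schwarz inequality and \eqref{uf}, we obtain
\begin{equation}\label{fprime}
\|f'(t)\|_t\le(1+C\delta)\|\partial_tu\|_t+C\delta E_t(u)^{1/2}\;.
\end{equation}

\emph{Step 3: the problem on a sphere.} For $c\in\R^N$ let
\[
F_{t,c}(\psi)=E_t(\psi)+\delta^{-2}\|\psi-c\|_t^2\;,\qquad
Q_t(c)=\min_\psi F_{t,c}(\psi)\;.
\]
Then $Q_t$ is a Laplacian, and $Q_t(c)\le\delta^{-2}\|c\|_t^2$. By \eqref{uf},
\begin{equation}\label{Qf}
Q_t(f(t))\le(1+3\delta^2)E_t(u)\;.
\end{equation}
The minimizer $R_tc$ is given by a resolvent. It is linear in $c$, and
satisfies $R_t\one=1$, $\|R_tc\|_t\le\|c\|_t$, and
\begin{equation}\label{pyth}
F_{t,c}(\psi)=Q_t(c)+F_{t,0}(\psi-R_tc)\;.
\end{equation}
Let $\gamma>0$ be small in terms of $\delta$ and $N$. By Remark \ref{sphere},
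there is a definable family $\cF$ which contains, for all $(p,x,t,c)$, a
function with $F_{t,c}\le(1+\gamma)Q_t(c)$. By Lemma \ref{int}(2), the
restriction of $F_{t,c}$ to $\cF$ is definable up to a factor $1+\gamma$,
jointly in all the variables. Hence $Q_t(c)$ is definable up to a factor
$1+C\gamma$. Definable choice now yields a Laplacian
$\widetilde Q_t\approx_{C\gamma}Q_t$ with definable coefficients. It also
yields, for each $S\subset\{1,\dots,N\}$, a definable selection
$\varphi_S(t,\cdot)\in\cF$ with
$F_{t,\one_S}(\varphi_S)\le(1+C\gamma)Q_t(\one_S)$.

Let $\psi_S$ be the truncation of $(\varphi_S-\gamma)/(1-2\gamma)$ to $[0,1]$.
Then $|\psi_S-\one_S|\le|\varphi_S-\one_S|/(1-2\gamma)$, and
$|\varphi_S-\one_S|\ge\gamma$ on the set $\{0<\psi_S<1\}$. Therefore
\begin{equation}\label{psiS}
F_{t,\one_S}(\psi_S)\le(1+C\gamma)Q_t(\one_S)\;,\qquad
\int_{\{0<\psi_S<1\}}W_t\le2\gamma^{-2}Q_t(\one_S)\;.
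\end{equation}

\emph{Step 4: dependence on the radius.} We claim that $T$ can be enlarged so
that, for $t\notin T$,
\begin{equation}\label{gradineq}
|\partial_t\psi_S|\le\gamma^2(1+|\nabla_\omega\psi_S|)
\end{equation}
at every point near which $\psi_S$ is $C^1$. Let $T'$ be the set of $t$ for
which this fails at some such point, and choose a point $\omega(t)$ of failure
definably. The functions $\omega(t)$ and $g(t)=\psi_S(t,\omega(t))$ have
uniformly bounded variation. If $|\omega'(t)|\le\gamma^2$, then
$|g'(t)|\ge|\partial_t\psi_S|-\gamma^2|\nabla_\omega\psi_S|>\gamma^2$. Hence
$\gamma^2|T'|\le\int_{T'}(|\omega'|+|g'|)\,dt$ is uniformly bounded, which
proves the claim.

Add finitely many points to $T$ so that, on each component of
$\R\setminus T$, the following hold. The coefficients of $\widetilde Q_t$ are
continuous, and the collection $\cT$ attached to $\widetilde Q_t$ by Lemma
\ref{tree} is constant. Each $\psi_S$ is jointly continuous, and its Lipschitz
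constant in $\omega$ is locally bounded in $t$. By \eqref{gradineq}, $\psi_S$
is then locally Lipschitz in $(t,\omega)$. Since $\partial_t\psi_S=0$ almost
everywhere outside $\{0<\psi_S<1\}$, \eqref{psiS} and \eqref{gradineq} give
$\|\partial_t\psi_S\|_t^2\le C\gamma^2Q_t(\one_S)$ for almost all $t$.

Define a linear map $\Phi_t$ by $\Phi_t\one=1$ and
$\Phi_t\one_S=\psi_S(t,\cdot)$ for $S\in\cT$. By \eqref{pyth}, \eqref{psiS}
and Lemma \ref{tree}, we can choose $\gamma$ so that for all $c$,
\begin{equation}\label{Phi}
F_{t,0}(\Phi_tc-R_tc)+\|(\partial_t\Phi_t)c\|_t^2\le\delta^2Q_t(c)\;.
\end{equation}
In particular,
\begin{equation}\label{Phi2}
F_{t,c}(\Phi_tc)\le(1+\delta^2)Q_t(c)\;,\qquad
\|\Phi_tc\|_t\le(1+\delta)\|c\|_t\;.
\end{equation}
The construction of $T$ is now complete. Let the numbers $\log\sigma_j$ list
the endpoints of its components, with repetitions, and let $\log M$ exceed
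its length. We increase $N$ if necessary. For an admissible annulus with
$r_1>0$, the interval $[\log r_1,\log r_2]$ does not meet $\overline T$.

\emph{Step 5: replacement on a shell.} Let $J=[\log r_-,\log r_+]$ be disjoint
from $\overline T$, and let $Z$ be the corresponding shell. Consider the ladder
\[
\cE_J(f)=\int_J\Big(\sum_i\widetilde m_if_i'^2+\widetilde Q_t(f)\Big)dt\;.
\]
For the averages $f$ of Step 2, \eqref{fprime} and \eqref{Qf} give
$\cE_J(f)\le(1+C\delta)E_Z(u)$. Let $\widetilde f$ be given by Proposition
\ref{ladder} with accuracy $\delta$, and put
$v(t,\cdot)=\Phi_t\widetilde f(t)$. The function $v$ is Lipschitz and belongs
to a fixed definable family. By \eqref{Phi} and \eqref{Phi2},
\begin{equation}\label{EZ}
E_Z(v)\le(1+C\delta)E_Z(u)\;,\qquad
\int_J\|v-\widetilde f\|_t^2\,dt\le C\delta^2E_Z(u)\;.
\end{equation}
Let $t_i$ be an end of $J$ at which $e^t\widetilde m_i(t)$ is largest. Then
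$\widetilde m_i(t)\,|\int_t^{t_i}ds/\widetilde m_i(s)|\le e^{-t}(r_+-r_-)$. By
the Cauchy--Schwarz inequality, every $g$ with $g(t_i)=0$ satisfies
\begin{equation}\label{hardy}
\int_Je^{2t}\widetilde m_ig^2\,dt\le(r_+-r_-)^2\int_J\widetilde m_ig'^2\,dt\;.
\end{equation}
Taking $g=f_i-\widetilde f_i$, and using \eqref{uf} and \eqref{EZ}, we find
\begin{equation}\label{L2Z}
\int_Z(u-v)^2w_p\le C\big(\delta^2r_+^2+(r_+-r_-)^2\big)E_Z(u)\;.
\end{equation}

\emph{Step 6: conclusion.} Suppose first that $r_1>0$. Part (1), with the sets
$\{x+e^t\omega:\omega\in C_i(t)\}$, follows from \eqref{uf} and from
\eqref{hardy} with $Z=A$ and $g=f_i-f_i(t_i)$.

For part (2), divide $A$ into at most $C/\delta$ shells, of thickness at most
$\delta r_1$ in $A^-$ and at most $\delta r_2$ elsewhere, so that $A^\circ$ and
$A^\pm$ are unions of shells. The functions $v$ of Step 5 agree on the common
spheres, because $\widetilde f=f$ there. Let $\chi$ be the radial, piecewise
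affine cutoff that equals $1$ on $A^\circ$ and $0$ outside $A$, and put
$\widetilde u=(1-\chi)u+\chi v$. Then
\[
|\nabla\widetilde u|^2\le(1+\delta)\big((1-\chi)|\nabla u|^2+\chi|\nabla v|^2\big)
+2\delta^{-1}|\nabla\chi|^2(u-v)^2\;.
\]
The oscillation of $\chi$ on a shell is at most $\delta/\eta$. Hence
\eqref{EZ} and \eqref{L2Z} give
$E_Z(\widetilde u)\le(1+C\delta\eta^{-2})E_Z(u)$ on each shell. Part (2)
follows, with room to spare, if $\delta$ is a small multiple of $\eta^3$.

If $r_1=0$, part (1) follows by letting the inner radius tend to zero. In part
(2) we may assume $E_A(u)>0$, since otherwise $u$ is constant on $A$. Make $u$
constant on a very small ball $B(x,r')$, with an arbitrarily small change in
$H^1$, and construct $v$ on $A(x;r',r_2)$. Since $\Phi_t\one=1$, the function
$v$ is constant on the inner sphere. Extend it by this constant, and take
$\chi=1$ on $B(x,(1-\eta)r_2)$.
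\end{proof}

\subsection{Covering a ball by admissible annuli}

To avoid a long list of thresholds, we argue in an ultrapower ${}^*\R$ of $\R$
with respect to a free ultrafilter on $\mathbb N$. A parameter, a ball or a
Lipschitz function over ${}^*\R$ is a sequence of ordinary ones, and a relation
between such objects holds if it holds for almost all indices. The words
``real'' and ``finitely many'' keep their ordinary meaning. The \emph{monad}
of a real point is the set of points infinitely close to it.

Fix $\eta$, and let $\sigma=(\sigma_1,\dots,\sigma_N)$ and $M$ be as in
Proposition \ref{annulus}. For each $p$ put $X_d=\R^d$, and let $X_{k-1}$ be
the closure of the set of discontinuities of $\sigma(p,\cdot)|_{X_k}$. The sets
$X_k$ are closed, $\dim X_k\le k$, and $X_{-1}=\varnothing$.

Now fix a parameter $p$ over ${}^*\R$. For a ball $B$ over ${}^*\R$, of radius
$r$, let $k$ be the least index such that $X_k$ meets $2B$. Let $j$ be the
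largest index such that $\sigma_j(y)/r$ is infinitesimal for some
$y\in X_k\cap2B$, with $j=0$ if there is none. The \emph{rank} of $B$ is the
pair $(d-k,j)$. We order the finitely many possible ranks lexicographically.
When we work in a given ball $B$, we use coordinates in which it is the unit
ball.

\begin{lem}\label{core}
Let $z\in B$ and $R\ge1$ be real. There are a point $x$ in the monad of $z$,
an infinitesimal $s\ge0$ and a real $r_z>0$ such that, for $s\le s'\le Rs$:
\begin{enumerate}
\item the annulus $A(x;s',r)$ is admissible for all real $r\in(0,r_z]$;
\item if $s>0$, the ball $B(x,s')$ has smaller rank than $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ be the least index such that $X_k$ meets the monad of $z$. Let $j$ be
the largest index such that $\sigma_j(x)$ is infinitesimal for some
$x\in X_k$ in this monad. The pair $(d-k,j)$ is at most the rank of $B$. If
$j=0$, take any $x\in X_k$ in the monad and $s=0$.

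Otherwise we use the selection argument of Ekeland \cite{Ek}. Start from a
point $x_0$ as in the definition of $j$. As long as there is $y\in X_k$ within
distance $4RM\sigma_j(x)$ of the current point $x$ with
$\sigma_j(y)<\sigma_j(x)/2$, move to $y$. All these points lie in
$X_k\cap B(x_0,8RM\sigma_j(x_0))$. This set is contained in the monad, so it
does not meet $X_{k-1}$. For almost every index it is therefore a compact set
on which $\sigma_j$ is continuous and positive, and the procedure stops. We
obtain $x\in X_k$ in the monad such that $\sigma_j(x)$ is infinitesimal and
\[
\sigma_j\ge\sigma_j(x)/2\quad\text{on }X_k\cap B(x,2Rs)\;,\qquad
s:=2M\sigma_j(x)\;.
\]
Thus $B(x,s')$ has rank at most $(d-k,j-1)$. By the maximality of $j$, the
numbers $\sigma_i(x)$ with $i>j$ are not infinitesimal. This gives (1).
\end{proof}

\begin{lem}\label{crude}
Theorem \ref{test}(1) holds. Moreover, there is a constant $C_0$ such that
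Theorem \ref{test}(2) holds with $C_0$ in place of both $1+\eta$ and $\eta$.
\end{lem}

\begin{proof}
Use Proposition \ref{annulus} with $\eta=1/4$. We claim that every ball $B$
over ${}^*\R$ is covered by the sets $A^\circ$ of finitely many admissible
annuli $A\subset2B$. We argue by induction on the rank. For each real
$z\in B$, apply Lemma \ref{core} with $R=2$, and assume $r_z\le1/2$. The set
$A(x;s,r_z)^\circ\cup B(x,2s)$ contains $B(z,r_z/2)$. Finitely many of the
balls $B(z,r_z/2)$ cover $B$, and the induction hypothesis applies to
$B(x,2s)$ when $s>0$. This proves the claim.

It follows that, for ordinary $p$ and $B$, the number of annuli required is
uniformly bounded. Otherwise a sequence $(p_n,B_n)$ requiring at least $n$
annuli would contradict the claim. By definable choice, the annuli can be
selected definably.

Performing the surgeries of Proposition \ref{annulus}(2) one after another
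gives the second assertion. Proposition \ref{annulus}(1) gives the inequality
of Theorem \ref{test}(1) with some uniform constant in place of $\eta$. To make
this constant small, cover $B$ by balls of radius $\rho r$ whose doubles lie in
$2B$ and have overlap bounded in terms of $d$, and take $\rho$ small.
\end{proof}

\subsection{Proof of Theorem \ref{test}}

The number of annuli in a covering depends on $\eta$, so the errors of
Proposition \ref{annulus} cannot simply be added. Instead, we choose disjoint
annuli that carry most of the energy, and we use Lemma \ref{crude} on what
remains.

\begin{proof}[Proof of Theorem \ref{test}(2)]
Fix $\eta\le1/8$. Call a surgery \emph{elementary} if it belongs to the family
of Proposition \ref{annulus} for this $\eta$, or to the family of Lemma
\ref{crude}. We prove the following statement, where $C_*\ge1$ does not depend
on $\eta$.

\smallskip
\emph{Claim.} Let $p$, $B$ and a Lipschitz function $u$ be given over ${}^*\R$,
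with $E_{2B}(u)$ finite, and let $\kappa>0$ be real. There is a composition of
finitely many elementary surgeries that is supported in $2B$, clears $B$, and
satisfies
\[
E_{2B}(\widetilde u)\le(1+C_*\eta)E_{2B}(u)+\kappa\;,\qquad
\int(\widetilde u-u)^2w_p\le\kappa r^2\;.
\]

The claim implies the theorem, with $(C_*+1)\eta$ in place of $\eta$. Indeed,
the compositions of at most $n$ elementary surgeries form a definable family.
Suppose that for each $n$ this family fails for some $(p_n,B_n,u_n)$. Then
$E_{2B_n}(u_n)>0$ by Lemma \ref{crude}, and we normalize this energy to $1$.
The resulting sequence contradicts the claim with $\kappa=\eta$.

We prove the claim by induction on the rank of $B$. It suffices to obtain
errors $O(\kappa)$ as $\kappa\to0$.

\emph{Step 1: choice of the annuli.} Let $\nu$ be the measure
$|\nabla u|^2w_p\,dx$ on $2B$. Let $\bar\nu$ be the ordinary measure on $2B$
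obtained by taking the weak limit of $\nu$ along the ultrafilter and adding
$\kappa$ times Lebesgue measure. If a set over ${}^*\R$ is infinitely close to a
real compact set $F$, then the standard part of its $\nu$-measure is at most
$\bar\nu(F)$.

Choose an ordinary integer $L\ge1$ with $E_{2B}(u)\le\kappa L$. Apply Lemma
\ref{core} with $R=2\cdot4^L$ at each real point $z\in B$. Put
$b_z(r)=\bar\nu(B(z,r)\setminus\{z\})$. There are arbitrarily small $r$ with
\begin{equation}\label{good}
b_z(r)-b_z((1-3\eta)r)\le3(d+1)\eta\,b_z(r)\;.
\end{equation}
Otherwise $b_z((1-3\eta)r)\le(1-3\eta)^{d+1}b_z(r)$ for all small $r$, so that
$b_z(r)=O(r^{d+1})$, which the Lebesgue term excludes.

By the Vitali covering theorem for Radon measures \cite[Theorem 2.8]{Ma}, there
are finitely many disjoint real balls $B_i=B(z_i,r_i)$, with $z_i\in B$ and
$r_i<\min\{r_{z_i},\kappa\}$, that satisfy \eqref{good} and
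$\bar\nu(B\setminus\bigcup B_i)<\kappa$. Write $b_i=b_{z_i}(r_i)$. Let $x_i$ and
$s$ be given by Lemma \ref{core} at $z_i$. Among the radii
$s,4s,\dots,4^{L-1}s$ there is one, say $s_i$, for which the annulus
$A_i=A(x_i;s_i,r_i)$ satisfies $\nu(A_i^-)\le\nu(B(x_i,r_i))/L$. Thus
$\sum_i\nu(A_i^-)\le\kappa$.

\emph{Step 2: annuli and cores.} Apply Proposition \ref{annulus}(2) on the
disjoint annuli $A_i$. Then, for each $i$ with $s_i>0$, apply the induction
hypothesis on the core $B(x_i,2s_i)$, with additive errors of sum at most
$\kappa$. The balls $B(x_i,(1-\eta)r_i)$ are now cleared. The energy has
increased by at most
\[
\eta\sum_i\big[\nu(A_i)+C_*\nu(B(x_i,s_i))+2C_*\nu(A_i^-)\big]+\kappa\;.
\]
Up to infinitesimals, $\nu(A_i)+\nu(B(x_i,s_i))\le b_i+\bar\nu(\{z_i\})$ and
$\nu(B(x_i,s_i))\le\bar\nu(\{z_i\})$. So the increase is at most
\begin{equation}\label{inc}
\eta\sum_i\big[b_i+C_*\bar\nu(\{z_i\})\big]+O(\kappa)\;.
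\end{equation}

\emph{Step 3: the remainder.} Let $F$ be the real compact set obtained by
removing from $B$ the open balls with centers $z_i$ and radii
$(1-3\eta/2)r_i$. Let $O$ be its closed $2\rho$-neighborhood, where $\rho>0$ is
real and small. Then $O\cap B(x_i,r_i)\subset A_i^+$, and the energy in $A_i^+$
has at most doubled. Outside the balls $B(x_i,r_i)$ the function has not
changed. By \eqref{good}, for small $\rho$ the present energy in $O$ is at most
\[
3\sum_i\bar\nu\big(B_i\setminus B(z_i,(1-3\eta)r_i)\big)+2\kappa
\le9(d+1)\eta\sum_ib_i+2\kappa\;.
\]
Cover a neighborhood of $F$ by finitely many balls of radius $\rho$ centered in
$F$. We can do this so that they split into at most $c_d$ classes, each
consisting of balls with disjoint doubles, where $c_d$ depends only on $d$.
Apply Lemma \ref{crude} to these balls, one class after another. The energy in
$O$ is multiplied by at most $C_0^{c_d}$, and all of $B$ is now cleared.

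Set $C_*=1+9(d+1)C_0^{c_d}$. Together with \eqref{inc}, the total increase of
energy is at most
\[
C_*\eta\sum_i\bar\nu(B_i)+O(\kappa)\le C_*\eta E_{2B}(u)+O(\kappa)\;.
\]
In $L^2(w_p)$, the changes made on the annuli, on the cores and on $O$ have
norms $O(\kappa)$, infinitesimal, and $O(\rho)$, respectively. This proves the
claim.
\end{proof}

\section{Capacities and time scales}\label{sec4}

\begin{thm}\label{cap}
Let $G_1,\dots,G_m$ be non-empty bounded open definable sets with disjoint
closures, and let $f\in\R^m$ be non-constant. Let $H$ be the least level for
which a path in $\{U\le H\}$ joins two sets $\overline G_i$, $\overline G_j$
with $f_i\ne f_j$. Suppose that $U<H$ on every $\overline G_i$. Then
\[
K_\e=\inf\Big\{\int|\nabla u|^2e^{-U/\e}dx:\ u=f_i\text{ on }G_i\text{ for all }i\Big\}
\]
is equivalent to a scale of Kramers type with barrier $-H$.
\end{thm}

\begin{lem}\label{scale}
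Let $g(\e)>0$. Suppose that for each $\eta>0$ there is a scale $g_\eta$ with
$g\approx_\eta g_\eta$ for small $\e$, and that
$\e^C\le g(\e)e^{-D/\e}\le\e^{-C}$ for small $\e$. Then $g$ is equivalent to a
scale of Kramers type with barrier $D$.
\end{lem}

\begin{proof}
The ratio $g_\eta/g_1$ has a limit in $(0,\infty)$. Hence the upper and lower
limits of $g/g_1$ differ by a factor of at most $(1+\eta)^2$, for every $\eta$,
and so $g\sim cg_1$. Put $k=cg_1e^{-D/\e}$. The definable function $\e k'/k$ has
a limit $\alpha$, which is finite by the assumed bounds. Take
$\ell=\e^{-\alpha}k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cap}]
Fix a ball $B$ whose interior contains $\{U\le H+1\}$. Let $K_\e^B$ be the same
infimum with the integral taken over $B$. We first show that
\begin{equation}\label{rough}
c\,\e^de^{-H/\e}\le K_\e^B\le K_\e\le C\e^{-2}e^{-H/\e}\;.
\end{equation}
For the upper bound, take $u=f_i\min\{1,(H-U)/\e\}$ on each component of
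$\{U<H\}$ that meets $G_i$, and $u=0$ elsewhere. For the lower bound, take a
rectifiable path in $\{U\le H\}$ from $G_i$ to $G_j$, where $f_i\ne f_j$. Apply
the Cauchy--Schwarz inequality along its translates by vectors of length at
most $\e$, on which $U\le H+C\e$, and average over the translates.

The minimizer for $K_\e^B$ is bounded by $\max|f_i|$. Multiplying it by a fixed
cutoff that is supported in $B$ and equals $1$ on $\{U\le H+1\}$, we obtain
$K_\e^{1/2}\le(K_\e^B)^{1/2}+Ce^{-(H+1)/(2\e)}$. By \eqref{rough},
$K_\e\sim K_\e^B$.

Now apply Theorem \ref{test}(2) to the weights that equal
$e^{-U/\e}+\Lambda\sum_i\one_{G_i}$ on $2B$ and $1$ elsewhere, with parameter
$p=(\e,\Lambda)$. Let $\cF$ be the resulting definable family of functions $v$,
and put
\[
I_{\e,\Lambda}(v)=\int_B|\nabla v|^2e^{-U/\e}dx+\Lambda\sum_i\int_{G_i}(v-f_i)^2dx\;.
\]
A competitor for $K_\e$ is constant on each $G_i$, so its energy does not depend
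on $\Lambda$. Hence $\inf_{\cF}I_{\e,\Lambda}\le(1+4\eta)K_\e$ for all
$\Lambda>0$. On the other hand, for fixed $\e$, weak compactness in $H^1(B)$
shows that $\sup_\Lambda\inf_{\cF}I_{\e,\Lambda}\ge K_\e^B$. By Lemma
\ref{int}(2), $\sup_\Lambda\inf_{\cF}I_{\e,\Lambda}$ is within a factor $1+\eta$
of a definable function of $\e$. Lemma \ref{scale} and \eqref{rough} complete
the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mass}]
The integral $\int_{\cV_i}e^{-U/\e}dx$ lies between $c\e^de^{-h/\e}$ and
$Ce^{-h/\e}$. By Lemmas \ref{int} and \ref{scale}, it is equivalent to a scale
of Kramers type with barrier $-h$. By \eqref{tail}, $Z_\e$ is equivalent to the
sum of these integrals. The assertion follows because ratios of scales
converge.
\end{proof}

The same argument shows that $Z_\e$ is equivalent to a scale of Kramers type
with barrier $-h$. Hence, for $\varnothing\ne A\subsetneq S_\star$, the function
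$1/Q_\e(\one_A)$ is equivalent to a scale of Kramers type with barrier at least
$4a$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Suppose that $\cP_k$ has been defined and has at least two blocks. Choose a
scale of Kramers type such that
\[
1/\theta^k_\e\sim\sum_{A\in\cP_k}Q_\e(\one_A)=\sum_{A\ne B}c_\e(A,B)\;.
\]
We have $2c_\e(A,B)=Q_\e(\one_A)+Q_\e(\one_B)-Q_\e(\one_{A\cup B})$. After
multiplication by $\theta_\e^k$, each term on the right is bounded, and is zero
or equivalent to a scale. Thus the limits $c_k(A,B)$ exist, and their sum is
$1$. Define $\cP_{k+1}$ as in the statement. It has fewer blocks than $\cP_k$,
and $\theta^k_\e Q_\e(\one_A)\to0$ for $A\in\cP_{k+1}$. This gives
$\theta^k_\e/\theta^{k+1}_\e\to0$.
\end{proof}

We identify functions on $\cP_k$ with functions on $S_\star$ that are constant
on blocks. For such a function,
\begin{equation}\label{limsup}
\lim_{\e\to0}\theta_\e^kQ_\e(f)=D_k(f):=\frac12\sum_{A\ne B}c_k(A,B)(f(A)-f(B))^2\;.
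\end{equation}

\begin{lem}\label{liminf}
Suppose that, along a sequence $\e\to0$, we have $f_\e\to f$ in $\R^{S_\star}$
and $\theta^k_\e Q_\e(f_\e)$ is bounded. Then $f$ is constant on the blocks of
$\cP_k$, and $\liminf\theta_\e^kQ_\e(f_\e)\ge D_k(f)$.
\end{lem}

\begin{proof}
The second assertion follows from the first by discarding the pairs that lie in
one block. The first is trivial for $k=1$. For $k>1$ we have
$\theta_\e^{k-1}Q_\e(f_\e)\to0$. By induction, $f$ is a function on $\cP_{k-1}$
with $D_{k-1}(f)=0$, so it is constant on the blocks of $\cP_k$.
\end{proof}

\section{A Poisson equation}\label{sec5}

Fix $k$, write $\theta_\e=\theta^k_\e$, and let $L_{\by}$ be the generator of
the chain $\by$. Note that $\theta_\e\ge e^{3a/\e}$ for small $\e$. Solutions of
elliptic equations below belong to $W^{2,s}_{\mathrm{loc}}$ for all $s<\infty$.

\begin{thm}\label{poisson}
For every $f:\cP_k\to\R$ there are uniformly bounded functions $\phi_\e$ such
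that $\sL_\e\phi_\e=0$ outside $\cV_\star$ and, for all $A\in\cP_k$,
\[
\lim_{\e\to0}\sup_{\cV_A}\Big(|\phi_\e-f(A)|
+|\theta_\e\sL_\e\phi_\e-(L_{\by}f)(A)|\Big)=0\;.
\]
\end{thm}

We start with a flatness estimate. It applies to the valleys of Section
\ref{s213} and also to the valley of Theorem \ref{ek}, for which $\cV^b$ is
defined with $h'$ in place of $h$.

\begin{lem}\label{flat}
Suppose that $\psi_\e\ge1$ and $|\sL_\e\psi_\e|\le1$ on $\cV^{3a}$, and that
$\int_{\cV^{2a}}|\nabla\log\psi_\e|^2dx\le e^{-c/\e}$ for some $c>0$. Then
$\sup_{\cV}\psi_\e/\inf_{\cV}\psi_\e\to1$.
\end{lem}

\begin{proof}
On a ball of radius $\e$, rescaled to unit size, the equation has bounded
coefficients. Harnack's inequality and interior estimates
\cite[Theorems 8.17, 8.18 and 9.11]{GT} give $|\nabla\log\psi_\e|\le C/\e$ on
$\cV^{2a}$. By Poincar\'e's inequality on this fixed domain, $\log\psi_\e$ is
exponentially close in $L^2$ to a constant. Together with the gradient bound,
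this shows that it is uniformly close to that constant on $\cV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Let $g=f-L_{\by}f$, and let $G=g(A)$ on $\cV_A$. Let $\phi_\e$ minimize
\[
\mathscr I_\e(u)=\theta_\e\sD_\e(u)+\int_{\cV_\star}(u-G)^2d\mu_\e\;.
\]
A minimizer with $|\phi_\e|\le\max|g|$ exists, by truncation and weak
compactness. It solves
\begin{equation}\label{EL}
\theta_\e\sL_\e\phi_\e=(\phi_\e-G)\one_{\cV_\star}\;.
\end{equation}
Since $\mathscr I_\e(\phi_\e)\le\mathscr I_\e(0)\le C$, we have
\[
\int_{\cV_i^{2a}}|\nabla\phi_\e|^2dx\le\e^{-1}Z_\e e^{(h+2a)/\e}\sD_\e(\phi_\e)
\le C\e^{-1}e^{-a/\e}\;.
\]
By Lemma \ref{flat}, applied to $\phi_\e+1+\max|g|$, the intervals
$\phi_\e(\cV_i)$ have length $o(1)$. Let $Y$ be their union, and compose
$\phi_\e$ with the contraction $s\mapsto\int_0^s\one_{\R\setminus Y}$. The
resulting function equals a constant $f_\e(i)$ on each $\cV_i$. Hence
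\[
Q_\e(f_\e)\le\sD_\e(\phi_\e)\;,\qquad\sup_{\cV_i}|\phi_\e-f_\e(i)|\to0\;.
\]
Let $\bar f$ be a limit point of $f_\e$. By Lemma \ref{liminf}, $\bar f$ is a
function on $\cP_k$, and along the corresponding sequence
\[
\mathscr I(\bar f)\le\liminf\mathscr I_\e(\phi_\e)\;,\qquad\text{where}\quad
\mathscr I(u)=D_k(u)+\sum_A\pi(A)(u(A)-g(A))^2\;.
\]
Testing $\mathscr I_\e$ with the minimizer in \eqref{Qe} and using
\eqref{limsup}, we get $\limsup\mathscr I_\e(\phi_\e)\le\mathscr I(f)$. The
functional $\mathscr I$ is strictly convex, and its Euler--Lagrange equation is
$u-L_{\by}u=g$. So $f$ is its unique minimizer, and $\bar f=f$. Thus
$\phi_\e\to f(A)$ uniformly on $\cV_A$, and the rest follows from \eqref{EL}.
\end{proof}

\section{Tightness and proof of Theorem \ref{main}}\label{sec6}

Part (1) was proved in Section \ref{sec4}. Part (2) is deduced from Theorem
\ref{poisson} along the lines of \cite{RS}.

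\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\phi_\e$ be given by Theorem \ref{poisson}. By It\^o's formula,
\[
\phi_\e(\widehat\bx_\e(t))-\int_0^t\theta_\e\sL_\e\phi_\e(\widehat\bx_\e(s))\,ds
\]
is a martingale. The integrand vanishes outside $\cV_\star$, so this martingale
is bounded up to the stopping time $S^\e(t)$, which is finite by recurrence.
After the time change $S^\e$, we find that
\begin{equation}\label{mart}
f(\by_\e(t))-\int_0^t(L_{\by}f)(\by_\e(s))\,ds
\end{equation}
differs from a martingale by at most $(1+t)\,o(1)$, where the bound is
deterministic.

Take $f=\one_{\{A\}}$. For a bounded stopping time $\varsigma$ of the
time-changed filtration and $\delta\le1$, optional stopping gives
\[
\mathbb P[\by_\e(\varsigma)=A,\ \by_\e(\varsigma+\delta)\ne A]\le C\delta+o(1)\;.
\]
By Aldous' criterion, the laws of $\by_\e$ are tight. Under every limit point,
the process starts from the prescribed block and \eqref{mart} is a martingale
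for every $f$. The only such law is that of $\by$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
The function
$\psi_\e(x)=\mathbb E_x\int_0^\infty e^{-t}\one_{\cV_\star}(\widehat\bx_\e(t))\,dt$
minimizes $\theta_\e\sD_\e(u)+\int(u-\one_{\cV_\star})^2d\mu_\e$. Testing with
$u=1$ shows that the minimum is at most $\mu_\e(\cV_\star^c)=o(1)$. As in the
proof of Theorem \ref{poisson}, the oscillation of $\psi_\e$ on each $\cV_i$
tends to zero. Since $\pi(i)>0$ for $i\in S_\star$, it follows that
$\psi_\e\to1$ uniformly on $\cV_\star$, which proves the assertion.
\end{proof}

\section{Proofs of the remaining results}\label{sec7}

\subsection{The Eyring--Kramers law}

\begin{proof}[Proof of Theorem \ref{ek}]
Let $u_\e$ be the equilibrium potential that equals $1$ on $\overline\cV$ and
$0$ on $\mathcal D$. The symmetry of the Green function of the process killed
on $\mathcal D$ gives the classical identity (see \cite{BEGK})
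\[
\int\mathbb E_x[\tau]\,\nu_\e(dx)
=\frac{\int u_\e e^{-U/\e}dx}{\e\int|\nabla u_\e|^2e^{-U/\e}dx}\;,
\]
where $\nu_\e$ is the normalized equilibrium measure on $\partial\cV$. Outside
$\overline\cV\cup\mathcal D$ we have $U\ge h'+a$. By \eqref{tail}, the numerator
is therefore equivalent to $\int_\cV e^{-U/\e}dx$, and hence to a scale of
Kramers type with barrier $-h'$. By Theorem \ref{cap}, the denominator is
equivalent to a scale of Kramers type with barrier $-H$.

It remains to remove the average. The function
$\psi_\e(x)=1+\mathbb E_x[\tau]$ satisfies $\sL_\e\psi_\e=-1$ on $\cV^{4a}$. Let
$\chi$ be a fixed cutoff that is supported in $\cV^{4a}$ and equals $1$ on
$\cV^{3a}$. Multiplying the equation by $\chi^2/\psi_\e$ and integrating by
parts, we get
\[
\int\chi^2|\nabla\log\psi_\e|^2e^{-U/\e}dx\le4\int|\nabla\chi|^2e^{-U/\e}dx
\le Ce^{-(h'+3a)/\e}\;.
\]
Thus $\int_{\cV^{2a}}|\nabla\log\psi_\e|^2dx\le Ce^{-a/\e}$, and Lemma
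\ref{flat} completes the proof.
\end{proof}

\subsection{The stationary process}

\begin{proof}[Proof of Theorem \ref{all}]
(1) Let $\|\cdot\|$ be the norm of $L^2(\mu_\e)$, and let $B$ be a ball whose
interior contains $\{U\le h+K+1\}$. Call a uniformly bounded family of
functions $(f_\e)$ \emph{regular} if, for each $\eta>0$, there is a definable
family $(g_\e)$ with $\limsup\|f_\e-g_\e\|\le\eta$. We may take $g_\e$ uniformly
bounded and supported in $B$. The regular families form an algebra that
contains the bounded continuous functions. If $(f_\e)$ is regular, then
$\int f_\e\,d\mu_\e$ converges. Indeed, by Lemma \ref{int}(2) it is eventually
within any prescribed distance of a bounded definable function of $\e$.

We claim that $R_\e=(1-\theta_\e\sL_\e)^{-1}$ preserves regularity. As $R_\e$ is
a contraction, it suffices to consider a definable family supported in $B$ with
$|g_\e|\le1$. The function $R_\e g_\e$ minimizes
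$F_\e(u)=\theta_\e\sD_\e(u)+\|u-g_\e\|^2$. The minimum is at most $1$, and
\[
\|u-R_\e g_\e\|^2\le F_\e(u)-\min F_\e\;.
\]
Since $\e\theta_\e\ge1$, we have $\int|\nabla R_\e g_\e|^2d\mu_\e\le1$. Apply
Theorem \ref{test}(2) to $R_\e g_\e$ on $B$. Truncate the result to $[-1,1]$, and
multiply it by a fixed definable cutoff that is supported in $B$ and equals $1$
on $\{U\le h+K+1\}$. The cutoff costs $o(1)$, because $\theta_\e\le e^{K/\e}$.
Thus a fixed definable family of Lipschitz functions supported in $B$ contains
a function with $F_\e\le\min F_\e+C\sqrt\eta+o(1)$. By Lemma \ref{int}(2) and
definable choice, such a function can be selected definably in $\e$. This
proves the claim.

For $t>0$, the operator $P_t^\e=e^{t\theta_\e\sL_\e}$ is obtained by applying to
$R_\e$ the function $s\mapsto e^{t(1-1/s)}$, which extends continuously to
$[0,1]$. By the spectral theorem, $P_t^\e$ is a limit in norm of polynomials in
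$R_\e$, uniformly in $\e$. Hence it preserves regularity. For bounded continuous
$f_j$ and $t_1<\dots<t_m$, the expression
\begin{equation}\label{fdd}
\mathbb E\prod_jf_j(\widehat\bx_\e(t_j))
=\int f_1P^\e_{t_2-t_1}\big(f_2P^\e_{t_3-t_2}(\cdots f_m)\big)\,d\mu_\e
\end{equation}
therefore converges. Since the measures $\mu_\e$ are tight, (1) follows.

(2) We use the forward--backward argument of \cite{LZ}. For $s<t$ put
$X=\widehat\bx_\e(t)-\widehat\bx_\e(s)$ and
$Y=\e^{-1}\int_s^t\nabla U(\widehat\bx_\e(r))\,dr$. Then $X+Y$ is a centered
Gaussian vector with covariance $2(t-s)I$. By reversibility, so is $-X+Y$. Hence
$\mathbb E|X|^4\le C(t-s)^2$, and the laws are tight in $C([0,\infty),\R^d)$. They
converge by (1). The limit lives on $\{U=h\}$ because $\mu_\e$ concentrates
there.

(3) Take the partition given by Theorem \ref{test}(1), with $\eta=1$, for a ball
containing $\{U\le h+1\}$. Add the complement of the ball as one more set, and
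let $\Pi_\e$ be the conditional expectation. For $|f|\le1$ we have
$\theta_\e\sD_\e(P^\e_tf)\le1/t$. Hence, uniformly in such $f$,
\[
\|(1-\Pi_\e)P_t^\e f\|^2\le C(\e\theta_\e t)^{-1}+o(1)\to0\;.
\]
For $g=(1-\Pi_\e)f$ we also have
$\|P^\e_tg\|^2=\langle g,(1-\Pi_\e)P^\e_{2t}g\rangle\to0$. So each $P_t^\e$ in
\eqref{fdd} can be replaced by $\Pi_\e P_t^\e\Pi_\e$ with an error $o(1)$, for all
uniformly bounded $f_j$. The indicators of the sets $\mathcal W_i^\e$ are
regular. Thus their masses converge, and the matrix of $\Pi_\e P_t^\e\Pi_\e$,
restricted to the sets with positive limiting mass, converges to a reversible
stochastic matrix $p_t$. Taking $m=3$ and $f_2=1$ gives $p_{s+t}=p_sp_t$. The
stationary process $\mathbf z$ with this transition function has the required
property.
\end{proof}

\subsection{A smooth potential without a scaling limit}

\begin{proof}[Proof of Proposition \ref{counter}]
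Let $\psi_1(x)=x$, and let $\psi_2$ be the inverse of the increasing
bi-Lipschitz map $s\mapsto s(2+\sin\log|s|)$. Choose $U$ with two maxima
$z_1<z_2$ of the same height $H$, such that for small $x$,
\[
U(z_j+x)=H-\exp\big(-\psi_j(x)^{-2}\big)\;.
\]
The derivatives of $\psi_2$ grow at most polynomially in $1/|x|$, so $U$ is
$C^\infty$ near $z_j$. Complete $U$ so that it has the stated critical points.

Let $I_j$ be the integral of $e^{(U-H)/\e}$ over a neighborhood of $z_j$, and put
$s_\e=|\log\e|^{-1/2}$. For each $\eta>0$, the integrand tends uniformly to $1$
where $|\psi_j|\le(1-\eta)s_\e$, and it is at most $\exp(-\e^{-c})$ where
$|\psi_j|\ge(1+\eta)s_\e$. Therefore
\[
I_1\sim2s_\e\;,\qquad I_2\sim2s_\e(2+\sin\log s_\e)\;.
\]
The scale function of the diffusion has derivative $e^{U/\e}$. Hence the first
jump of $\by_\e$ goes to the left with probability $I_2/(I_1+I_2)+o(1)$. This
quantity does not depend on $\theta_\e$, and it has lower limit $1/2$ and upper
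limit $3/4$. Convergence in the Skorokhod topology to a chain that leaves its
initial state would force it to converge.
\end{proof}

\appendix

\section{Integration of definable functions}

In this appendix we prove Lemma \ref{int}. In an elementary extension of
$\Ranexp$, write $g\prec k$ if $g/k$ is infinitesimal, and $g\asymp k$ if $g/k$
and $k/g$ are finite. The \emph{value group} of a subfield is its multiplicative
group modulo $\asymp$. We use two known results.
\begin{itemize}
\item Every definable function is piecewise given by terms built from the ring
operations, restricted analytic functions, $\exp$ and $\log$
\cite[Section 4]{DMM}.
\item Let $K\subset K'$ be elementary extensions of $\R_{\mathrm{an}}$, the
structure without $\exp$. If $K'$ is generated over $K$ by finitely many elements
under the functions definable in $\R_{\mathrm{an}}$, then the quotient of their
value groups has finite rational rank \cite[Section 3]{DMM},
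\cite[Section 5]{vdD2}.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{int}]
(1) We show that for every point $(p,y)$ in an elementary extension there is a
definable $G$ with $\partial_yG(p,y)\approx_\eta f_p(y)$. By the compactness
theorem, finitely many functions $G$ then suffice for all real $(p,y)$. For each
$p$ they are used on a bounded number of intervals, and we add constants to
obtain a continuous function.

Let $K$ be the definable closure of $\R$ and $p$, and write $f=f_p(y)$. If $f=0$
or $y\in K$, a linear function will do. Otherwise, the value of a $K$-definable
function at $y$ determines the function on a $K$-definable interval around $y$.
So $d/dy$ is a derivation on the field of these values, with constant field $K$.
Put $g^\dagger=g'/g$. Call $g\ne0$ \emph{new} if $g\asymp c$ for no $c\in K$. Then
\begin{equation}\label{small}
u'\prec g^\dagger\qquad\text{if $u$ is finite and $g$ is new.}
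\end{equation}
Indeed, otherwise $|u|\le C$ and $|g^\dagger|\le C|u'|$ for some real $C$. These
inequalities hold on a $K$-definable interval around $y$ on which $u$ is monotone
and $g$ is $C^1$ and does not vanish. For $y_0\in K$ in this interval, we get
$|\log(g(y)/g(y_0))|\le2C^2$, so $g$ is not new.

Represent $f$ by a term. Let $F$ be the field generated over $K$ by $y$, by the
values of the subterms, and by the values of all partial derivatives of the
restricted analytic functions that occur, at their respective arguments. Then $F$
is closed under the derivation and contains $f$. By the second result above, its
value group has finite rank over that of $K$.

Suppose that $g_1,\dots,g_m\in F$ are new and
$g_1^\dagger\prec\dots\prec g_m^\dagger$. A relation $\prod g_i^{n_i}=cu$, with
$n_i\in\mathbb Z$, $c\in K$ and $u\asymp1$, gives
$\sum n_ig_i^\dagger=u'/u\prec g_1^\dagger$ by \eqref{small}. So all the $n_i$
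vanish, and $m$ is bounded by the rank.

If $F$ has no new element, then $f/c-1$ is infinitesimal for some $c\in K$, and we
take $G=cy$. Otherwise, by the previous paragraph, there is a new $g\in F$ for
which $g^\dagger$ is minimal with respect to $\prec$. Put $k=f/g^\dagger$. If $k$
is not new, then $k/c-1$ is infinitesimal for some $c\in K$, and we take
$G=c\log|g|$. If $k$ is new, then $u=g^\dagger/k^\dagger$ is finite by minimality,
and $G=uk$ satisfies
\[
G'=k(u'+g^\dagger)=f\,(1+u'/g^\dagger)\;.
\]
By \eqref{small}, this proves (1).

(2) and (3). We use the Knothe--Rosenblatt construction \cite{Kn}. Put $f_n=f_p$.
Given $f_k$, a function of $(y_1,\dots,y_k)$, let $G_k$ be given by (1) in the
variable $y_k$, normalized to vanish at $y_k=-\infty$. Let $f_{k-1}$ be its value
at $y_k=+\infty$. By Fubini's theorem, $f_0$ is within a factor $(1+\eta)^n$ of
$\int f_p$. This proves (2).

Define $y=\Gamma_p(z)$ recursively. Let $y_k$ be the least solution of
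$G_k(y_1,\dots,y_k)=z_kf_{k-1}(y_1,\dots,y_{k-1})$, and put $y_k=0$ if the
right-hand side vanishes. The image of Lebesgue measure has density
$\prod_k\partial_kG_k/f_{k-1}$, which is almost everywhere within a factor
$(1+\eta)^n$ of $f_p/f_0$. This proves (3).
\end{proof}

\end{document}
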